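\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\ls}{\log^{\star}}
\newcommand{\best}{\mathrm{best}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newenvironment{proof}{\noindent{\bf Proof:} }{\ $\diamondsuit$\medskip}

\begin{document}

\title{DIRECT CONFLICT COMPUTATION YIELDS AN OPTIMAL $O(n\log n)$ ALGORITHM
FOR THE LARGEST EMPTY RECTANGLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the axis-parallel rectangle of largest area that lies in a given
box and avoids $n$ given points can be found in $O(n\log n)$ deterministic
time. This matches the known lower bound. The best previous bounds were
$O(n\log^2 n)$ for deterministic algorithms and $O(n\,2^{O(\ls n)}\log n)$ for
randomized ones.

The algorithm searches Monge matrices in a way that resembles an acceleration principle of Seidel and
Devillers. It also applies when the obstacles are non-crossing horizontal and
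vertical segments.
\end{abstract}

\section{Introduction}

A geometric algorithm often misses the optimal complexity because every object
is sent through a search structure of logarithmic depth. The {\em largest empty
rectangle} problem is an old example. We are given $n$ points in an
axis-parallel box, and we look for an axis-parallel rectangle of maximum area,
inside the box, with no point in its interior.

Naamad, Lee and Hsu~\cite{NLH} solved the problem in quadratic time. Chazelle,
Drysdale and Lee~\cite{CDL} obtained $O(n\log^3 n)$, and in 1987 Aggarwal and
Suri~\cite{AS} obtained $O(n\log^2 n)$. The next improvement came in 2021, when
Chan~\cite{Chan} gave a randomized algorithm of expected complexity
$O(n\,2^{O(\ls n)}\log n)$. On the other side, $\Omega(n\log n)$ operations are
necessary in the algebraic decision tree model~\cite{MOS}. To our knowledge
these are the best bounds so far, and the existence of an $O(n\log n)$
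algorithm was open, with or without randomization.

Seidel~\cite{Seidel} found a way to avoid a search structure when the objects
are connected to one another, and Devillers~\cite{Dev} turned it into a general
principle. The problem is first solved for a small sample. The conflicts
between all the objects and this partial solution, that is, the conflict graph
of Clarkson and Shor~\cite{CS}, are then computed directly, in linear time, from
the additional structure. Only the sample pays for the full search.

A similar pattern appears in our method for finding the maximum of a Monge matrix inside a band.
The additional structure is the order of the rows and columns. Our sample is
deterministic, and one computation of the conflict graph is enough. If the
matrix has $m$ rows and columns and the boundary of the band has $t$ steps, the
cost drops from $O(m\log t)$ to $O(m+t\log t)$. Related reductions, which solve
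a few rows first, are used for staircase matrices by Aggarwal and
Klawe~\cite{AK} and by Klawe and Kleitman~\cite{KK}. What we need here is the
dependence on $t$.

Two geometric facts complete the algorithm. First, the optimal rectangle
contains a cell of one of $O(\log n)$ grids, and it is not much larger than this
cell. Grids of this kind were used by Dumitrescu and Jiang~\cite{DJ} for
approximation. We use them to reduce the exact problem to band problems of total
size $O(n\log n)$; the link between rectangles around a fixed point and Monge
matrices is classical~\cite{MOS,AS}. Second, a point cannot create steps in
bands with many steps at nearby scales. We deduce that the terms $t\log t$ also
add up to $O(n\log n)$.

This paper thus closes the gap with a deterministic $O(n\log n)$ algorithm
(Theorem~\ref{main}). The only external result used in its proof is the matrix
searching algorithm of~\cite{SMAWK}.

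\section{Tiles and Conflict Graphs}

\subsection{Description of the Problem}

A matrix $M$ with $m$ rows and $m'$ columns is {\em Monge} if
\begin{equation}\label{monge}
M(i,j)+M(i',j')\le M(i,j')+M(i',j)
\qquad\mbox{whenever $i<i'$ and $j<j'$.}
\end{equation}
Its submatrices and its transpose are Monge as well. Let $\psi$ and $\varphi$
be nondecreasing functions from the rows to $\{0,\ldots,m'\}$. They define the
{\em band}
\[
\{(i,j)\ :\ \psi(i)<j\le\varphi(i)\},
\]
which may have empty rows. The {\em band problem} asks for a largest entry of
$M$ in the band.

The number of distinct pairs $(\psi(i),\varphi(i))$ is denoted by $t$ and called
the number of {\em steps}. The rows that share a pair form an interval, called a
{\em row group}. Cutting the columns after each value of $\psi$ and $\varphi$
gives at most $2t+1$ {\em column groups}. The product of a row group and a
column group is either inside the band or disjoint from it.

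\subsection{The Tiles}

Build a balanced binary tree on the column groups. A node $\nu$ represents an
interval $C_\nu$ of columns. Let $R_\nu$ be the set of rows $i$ such that
$\{i\}\times C_\nu$ is inside the band. The condition $\psi(i)<\min C_\nu$
defines a prefix of the rows, and $\varphi(i)\ge\max C_\nu$ defines a suffix.
Hence $R_\nu$ is an interval, made of whole row groups.

If $\mu$ is the parent of $\nu$, then $R_\mu\subseteq R_\nu$, so
$R_\nu\setminus R_\mu$ consists of at most two intervals. The product of such a
nonempty interval with $C_\nu$ is called a {\em tile}. For the root we use
$R_\nu$ itself.

Each tile is a full Monge matrix and can be searched in time linear in its
number of rows and columns. But a column may belong to tiles at every level of
the tree, so searching all the tiles costs $O((m+m')\log 2t)$.

\subsection{The Conflict Graph}

For a row $i$ and a column group $C$, let $\best(i,C)$ be the smallest $j\in C$
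that maximizes $M(i,j)$. The {\em sample} of $C$ consists of the first and last
rows of the tiles that meet $C$. Let $T$ be such a tile, with first row $i_1$
and last row $i_2$. A column $j\in C$ is {\em in conflict} with $T$ if
\[
\best(i_2,C)\le j\le\best(i_1,C).
\]
Conflicts between rows and tiles are defined in the same way in the transposed
matrix, with row groups in place of column groups. The {\em conflict graph}
joins each tile to the rows and columns in conflict with it.

\subsection{Conditions of Computation}

We work on a real RAM, with integers of $O(\log n)$ bits for indices. The floor
function is not used. Logarithms are in base 2. Matrices are never stored, and
an entry is evaluated in constant time when it is needed. We rely on the
following result.

\begin{itemize}
\item {\em Matrix searching}~\cite{SMAWK}. The leftmost maximum of every row of
a $p\times q$ Monge matrix can be found in $O(p+q)$ deterministic time.
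\end{itemize}
(With the order of the rows reversed, a matrix that satisfies (\ref{monge}) is
totally monotone in the sense of~\cite{SMAWK}.)

\section{Analysis}

\begin{lemma}\label{tiles}
There are $O(t)$ tiles, and they partition the band. Each row group and each
column group meets $O(\log 2t)$ tiles. The sorted lists of the tiles that meet
each group can be built in $O(m+m'+t\log t)$ total time.
\end{lemma}

\begin{proof}
Each node gives at most two tiles. An entry $(i,j)$ is in the band if and only
if $i\in R_\nu$ for the leaf $\nu$ that contains $j$. It then lies in exactly one
tile, which belongs to the highest ancestor $\mu$ of $\nu$ with $i\in R_\mu$.

A column group meets only tiles of its ancestors. A row $i$ meets one tile for
each maximal node $\nu$ with $C_\nu\subseteq(\psi(i),\varphi(i)]$, and there are
at most two such nodes on each level. All the rows of a group meet the same
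tiles.

The groups are found in $O(m+m')$ time, and each $R_\nu$ by binary search among
the row groups. We sort the tiles by their first row and append each of them to
the lists of its column groups. The lists of the row groups are built
symmetrically.
\end{proof}

\begin{lemma}\label{mono}
For a fixed column group $C$, the column $\best(i,C)$ is nonincreasing in $i$.
Consequently, if a tile $T$ meets $C$ and $i$ is a row of $T$, then $\best(i,C)$
is in conflict with $T$.
\end{lemma}

\begin{proof}
Let $j=\best(i,C)$, let $i'>i$, and let $j'>j$ be in $C$. By (\ref{monge}),
$M(i',j)-M(i',j')\ge M(i,j)-M(i,j')\ge0$. So $j'$ is not the leftmost maximum of
row $i'$ in $C$.
\end{proof}

\begin{lemma}\label{graph}
The conflict graph has $O(m+m'+t\log t)$ edges, and it can be computed within
the same time bound.
\end{lemma}

\begin{proof}
Suppose that a column group $C$ meets $q$ tiles. Its sample has at most $2q$
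rows, which are known in sorted order. Matrix searching gives $\best(i,C)$ for
all of them in $O(|C|+q)$ time.

The $q$ tiles have disjoint intervals of rows. By Lemma~\ref{mono}, the
corresponding intervals of conflicting columns follow one another along $C$ and
can share only their endpoints. Their total size is thus at most $|C|+q$. We sum
over $C$ with Lemma~\ref{tiles}. The rows are treated in the same way.
\end{proof}

\section{Accelerated Algorithm}

The conflict graph lets a row or a column go directly to the tiles where it can
matter, without visiting the other levels of the tree. The algorithm has two
phases.
\begin{enumerate}
\item Compute the tiles and the conflict graph. Handle the groups in increasing
order, so that each tile receives its rows and columns sorted.
\item In each tile, apply matrix searching to the submatrix formed by the
conflicting rows and columns. Return the largest entry found.
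\end{enumerate}

\begin{theorem}\label{band}
A band problem with $m$ rows, $m'$ columns and $t$ steps can be solved in
$O(m+m'+t\log t)$ deterministic time.
\end{theorem}

\begin{proof}
The second phase is linear in the size of the conflict graph, so the time bound
follows from Lemma~\ref{graph}.

For correctness, let $(i,j)$ be the lexicographically smallest position of the
maximum in the band. Let $T$ be its tile and let $C$ be the group of column $j$.
Since $\{i\}\times C$ is inside the band, $j=\best(i,C)$. By Lemma~\ref{mono},
$j$ is in conflict with $T$. Similarly, $i$ is the first row of its group that
maximizes column $j$, so $i$ is in conflict with $T$. The entry $(i,j)$
therefore belongs to the submatrix searched in $T$.
\end{proof}

\section{Applications}

Let $P$ be a set of $n\ge2$ points in a box. After scaling the two axes, the box
is the unit square. Rectangles are open and axis-parallel, and a rectangle is
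{\em empty} if it contains no point of $P$. The maximum area of an empty
rectangle in the square is denoted by $A$. No general position is assumed.

\subsection{Anchors}

A {\em dyadic cell of type} $(\sigma,\rho)$ is a half-open cell of the regular
grid with $2^\sigma$ columns and $2^\rho$ rows. It is {\em free} if it contains
no point of $P$. Let $k$ be the least value of $\sigma+\rho$ over all free
cells. By the pigeonhole principle, $k\le k_0=\lceil\log(n+1)\rceil$.

We shall use twice the following fact: an open interval of length greater than
$2\delta$ contains two consecutive multiples of $\delta$.

\begin{lemma}\label{estimate}
We have $2^{-k}\le A\le16\cdot2^{-k}$, and $k$ can be computed in $O(n\log n)$
time.
\end{lemma}

\begin{proof}
The interior of a free cell is an empty rectangle, which gives the first
inequality. An open interval of length $w\le1$ contains a closed dyadic interval
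of length at least $w/4$: take for $\delta$ the largest power of two with
$2\delta<w$. So an optimal rectangle contains a free cell of area at least
$A/16$.

We compute the first $k_0+4$ binary digits of every coordinate, with one
comparison per digit. The cell of a point in any grid used below is then
available in constant time. For each $\sigma\le k_0$ we mark the occupied cells
of type $(\sigma,k_0-\sigma)$. The table of type $(\sigma,\rho-1)$ follows from
that of type $(\sigma,\rho)$ by joining pairs of cells. The sizes of these
tables decrease geometrically, so each $\sigma$ costs $O(n)$.
\end{proof}

Put $K=k+4$. For each {\em scale} $\sigma\in\{0,\ldots,K\}$, consider the grid
whose cells have width and height
\[
w_\sigma=2^{-\sigma},\qquad h_\sigma=2^{\sigma-K}.
\]
It has $2^K=O(n)$ cells. An {\em anchor} is an empty open cell of one of these
grids. The {\em window} of a cell is obtained by extending it by $4w_\sigma$ to
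the left and to the right and by $128h_\sigma$ upwards and downwards, without
leaving the square. At each scale, a point lies in $O(1)$ windows.

\begin{lemma}\label{anchor}
An optimal rectangle contains an anchor and lies in the window of this anchor.
\end{lemma}

\begin{proof}
Let $w$ and $h=A/w$ be its width and height. Choose the integer $\sigma$ with
$2w_\sigma<w\le4w_\sigma$. By Lemma~\ref{estimate},
\[
4h_\sigma=\frac{2^{-k}}{4w_\sigma}\le h<\frac{16\cdot2^{-k}}{2w_\sigma}
=128h_\sigma .
\]
Since $w,h\le1$, we have $0\le\sigma\le K$. The lower bounds on $w$ and $h$ show
that the rectangle contains a cell of scale $\sigma$, and this cell is empty.
The upper bounds show that the rectangle lies in its window.
\end{proof}

\subsection{The Bands of an Anchor}\label{bands}

Fix an anchor and put the origin at its center. We look for the largest empty
rectangle that contains the anchor and lies in its window.

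A point in the open vertical strip spanned by the anchor bounds the top or the
bottom of every such rectangle. A point in the open horizontal strip bounds its
left or right side. We shrink the window accordingly and obtain an open
rectangle $W$. Every point of $P\cap W$ lies in one of the four closed
{\em quadrants} NE, NW, SE, SW that start at the corners of the anchor.

Let $a_1<\cdots<a_m$ be the abscissae of the points of $P\cap W$ in NE and SE,
together with the abscissa of the right side of $W$. We define two sequences.
\begin{itemize}
\item $u_i$ is the least value of $|y|$ over the points $(x,y)\in P\cap W$ of NE
with $x<a_i$. If there is no such point, we use the top side of $W$.
\item $d_i$ is defined in the same way with SE and the bottom side of $W$.
\end{itemize}
Both are nonincreasing. By reflection, the left half gives an increasing
sequence $a'_1,\ldots,a'_{m'}$ of distances and two nonincreasing sequences
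$u'_j$ and $d'_j$.

For every pair $(i,j)$, the rectangle
\[
(-a'_j,\,a_i)\times\bigl(-\min(d_i,d'_j),\,\min(u_i,u'_j)\bigr)
\]
is empty and contains the anchor. Conversely, an empty rectangle that contains
the anchor and lies in the window is contained in one of these: move its
vertical sides outwards to the nearest values $a_i$ and $-a'_j$. We must
therefore maximize
\begin{equation}\label{area}
(a_i+a'_j)\bigl(\min(u_i,u'_j)+\min(d_i,d'_j)\bigr).
\end{equation}

Define the nondecreasing functions
\[
\varphi(i)=\#\{j:u'_j>u_i\},\qquad\psi(i)=\#\{j:d'_j>d_i\},
\]
and let $t$ be the number of distinct pairs $(\psi(i),\varphi(i))$. We call it
the number of steps of the anchor.

\begin{lemma}\label{one}
If the points of the window are sorted by abscissa and have been scanned to
obtain $W$ and the six sequences, the maximum of (\ref{area}) is found in
$O(m+m'+t\log t)$ time.
\end{lemma}

\begin{proof}
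The functions $\varphi$ and $\psi$ are obtained by merging monotone sequences.
The pairs $(i,j)$ fall into four classes.

If $j\le\min(\varphi(i),\psi(i))$, the height is $u_i+d_i$. For each $i$ it is
enough to try the largest such $j$.

If $j>\max(\varphi(i),\psi(i))$, the height is $u'_j+d'_j$. For each $j$ it is
enough to try the largest such $i$. These indices are found in one scan.

If $\psi(i)<j\le\varphi(i)$, the area is $M(i,j)=(a_i+a'_j)(u_i+d'_j)$. This
formula defines $M$ for all pairs. For $i<i'$ and $j<j'$, the left side of
(\ref{monge}) minus its right side equals
\[
(a_{i'}-a_i)(d'_{j'}-d'_j)+(u_{i'}-u_i)(a'_{j'}-a'_j)\le0 .
\]
So this class is a band problem with $t$ steps, and Theorem~\ref{band} applies.

The class $\varphi(i)<j\le\psi(i)$ is symmetric, with $u$ and $d$ exchanged.
\end{proof}

\subsection{Counting the Steps}

A point may be relevant to anchors of every scale. We show that if it creates a
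step in an anchor that has many steps, then it must be irrelevant at many of the
preceding scales. For $p=(x,y)\in P$ we use the following notation.
\begin{itemize}
\item $S(p)$ is the set of scales $\sigma$ for which the rectangle
$(x-w_\sigma,x)\times(y,y+h_\sigma)$ is empty.
\item For $\sigma\in S(p)$, we put $\ell(p,\sigma)=\sigma-\sigma'$, where
$\sigma'$ is the largest element of $S(p)$ with $\sigma'\le\sigma-4$. If there
is no such element, we put $\ell(p,\sigma)=\lceil\log|P|\rceil$.
\end{itemize}

\begin{lemma}\label{telescope}
For every point $p$, we have $\sum_{\sigma\in S(p)}\ell(p,\sigma)=O(\log n)$.
\end{lemma}

\begin{proof}
Let $\sigma_1<\sigma_2<\cdots$ be the elements of $S(p)$. Each of the first four
terms is $O(\log n)$. For $r\ge5$ we have $\sigma_{r-4}\le\sigma_r-4$, hence
$\ell(p,\sigma_r)\le\sigma_r-\sigma_{r-4}$. These differences add up to at most
$4K$.
\end{proof}

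\begin{lemma}\label{kraft}
Consider an anchor of scale $\sigma$ whose function $\psi$ takes $\theta+3$
distinct values, with $\theta\ge1$. Its window contains a set $Q$ of $\theta$
points of $P$ such that $\sigma\in S(p)$ for all $p\in Q$, and
\[
\theta\log\frac{\theta}{257}\le\sum_{p\in Q}\ell(p,\sigma).
\]
\end{lemma}

\begin{proof}
Choose rows $i_1<\cdots<i_{\theta+3}$ on which $\psi$ is strictly increasing.
For $s\le\theta+2$, put $j_s=\psi(i_s)+1$. Then
$\psi(i_s)<j_s\le\psi(i_{s+1})$, which means that
$d_{i_{s+1}}<d'_{j_s}\le d_{i_s}$. For $2\le s\le\theta+1$ we get
\begin{equation}\label{chain}
d_{i_{s+2}}<d'_{j_{s+1}}\le d_{i_{s+1}}<d_{i_s}<d_{i_1}.
\end{equation}
In particular, neither $d_{i_s}$ nor $d'_{j_{s+1}}$ comes from the bottom side
of $W$. The first is attained by a point $p_s$ of SE with abscissa less than
$a_{i_s}$, and the second by a point $v_s$ of SW. The points $p_s$ have distinct
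ordinates. Let $Q$ be the set of these $\theta$ points.

We first check that $\sigma\in S(p_s)$. Consider the rectangle spanned by $p_s$
and the upper left corner of the anchor. It lies in $W$ and meets no quadrant
other than SE. A point of $P$ in it would be strictly to the left of $p_s$ and
strictly above it, contrary to the definition of $d_{i_s}$. So this rectangle is
empty. Its width is at least $w_\sigma$ and its height is at least $h_\sigma$,
as required.

The point $v_s$ is strictly to the left of $p_s$, at horizontal distance less
than $9w_\sigma$, the largest possible width of the window. It is above $p_s$ by
$g_s=d_{i_s}-d'_{j_{s+1}}$. By (\ref{chain}), $0<g_s<d_{i_s}-d_{i_{s+2}}$. All
the values $d_i$ lie in an interval of length $128h_\sigma$, so
\[
\sum_s g_s\le256\,h_\sigma .
\]

Now let $\sigma'\in S(p_s)$ with $\sigma'\le\sigma-4$. The empty rectangle of
scale $\sigma'$ attached to $p_s$ has width at least $16w_\sigma$, and it does
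not contain $v_s$. Hence $g_s\ge h_{\sigma'}=2^{\sigma'-\sigma}h_\sigma$. Thus
$2^{-\ell(p_s,\sigma)}\le g_s/h_\sigma$ when such a $\sigma'$ exists. Otherwise
$2^{-\ell(p_s,\sigma)}\le1/|P|$. It follows that
\[
\sum_{p\in Q}2^{-\ell(p,\sigma)}\le256+1 .
\]
If $\bar\ell$ is the mean of $\ell(p,\sigma)$ over $Q$, convexity gives
$\theta\,2^{-\bar\ell}\le257$. This is the stated inequality.
\end{proof}

\begin{theorem}\label{steps}
The sum of $m+m'+t\log t$ over all the anchors is $O(n\log n)$.
\end{theorem}

\begin{proof}
There are $O(\log n)$ scales. Each has $O(n)$ anchors, and each point lies in
$O(1)$ of their windows. So the sum of $m+m'$ is $O(n\log n)$.

Let $t_\psi$ and $t_\varphi$ be the numbers of distinct values of $\psi$ and
$\varphi$. Both are at most $m$, and $t\le t_\psi+t_\varphi$. By
Lemma~\ref{kraft},
\[
t_\psi\log t_\psi=O\Bigl(m+\sum_{p\in Q}\ell(p,\sigma)\Bigr),
\]
where $Q$ is taken to be empty if $t_\psi\le3$. A pair $(p,\sigma)$ occurs on
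the right for $O(1)$ anchors, and only if $\sigma\in S(p)$. By
Lemma~\ref{telescope}, the sum of $t_\psi\log t_\psi$ over all the anchors is
$O(n\log n)$. Reflecting the square in a horizontal line exchanges $\psi$ and
$\varphi$, and gives the same bound for $t_\varphi\log t_\varphi$.
\end{proof}

\subsection{Largest Empty Rectangle among Points}

\begin{theorem}\label{main}
The largest empty rectangle among $n$ points in a box can be found in
$O(n\log n)$ deterministic time.
\end{theorem}

\begin{proof}
Sort $P$ by abscissa and compute $k$ by Lemma~\ref{estimate}. At each scale,
scan $P$ in sorted order and append each point to the lists of the $O(1)$
windows that contain it. This takes $O(n)$ time per scale and produces sorted
lists. A constant number of scans of a list tell whether the cell is an anchor
and, if so, give $W$ and the sequences of Section~\ref{bands}.

Apply Lemma~\ref{one} to every anchor and return the largest rectangle found.
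All the rectangles considered are empty, and by Lemma~\ref{anchor} one of them
is optimal. By Theorem~\ref{steps}, the total time is $O(n\log n)$.
\end{proof}

{\bf Remark:} Lemma~\ref{anchor} alone already improves on the earlier bounds.
A band can be cut into staircase matrices. These can be searched with an inverse
Ackermann overhead~\cite{KK}, or in linear expected time by an algorithm of
Chan~\cite{ChanMatrix}. This leads to $O(n\alpha(n)\log n)$ deterministic time
and to $O(n\log n)$ expected time. Theorems~\ref{band} and~\ref{steps} give the
optimal bound without randomization.

\subsection{Largest Empty Rectangle among Segments}

Let the obstacles now be $n$ closed horizontal or vertical segments in the box.
We assume that they do not cross: a horizontal and a vertical segment can meet
only at an endpoint of one of them. A rectangle is empty if it meets no segment.

\begin{theorem}
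The largest empty rectangle among $n$ non-crossing horizontal and vertical
segments in a box can be found in $O(n\log n)$ deterministic time.
\end{theorem}

\begin{proof}
Let $P$ be the set of endpoints. Free cells and anchors are now required to
avoid the segments. Three changes are needed.

First, the vertical decomposition of the segments cuts the square into $O(n)$
empty rectangles, so $A=\Omega(1/n)$. The inequalities of Lemma~\ref{estimate}
still hold, so we can take $k_0=\log n+O(1)$. A segment meets a run of
consecutive cells in one row or one column of a grid. Each table of
Lemma~\ref{estimate} is therefore filled in $O(n)$ time by prefix sums.
Lemma~\ref{anchor} is unchanged.

Second, a segment that meets one of the two strips of an anchor bounds one side
of every empty rectangle containing the anchor. We use it to shrink the window,
and it is then disjoint from $W$. Any other segment lies in a single quadrant. A
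rectangle containing the anchor meets such a segment if and only if it contains
the endpoint nearer to the anchor. Once $W$ is known, we are thus left with the
problem of Section~\ref{bands} for the points of $P\cap W$. The proofs of
Lemma~\ref{one} and Theorem~\ref{steps} apply to it, with $S(p)$ defined with
respect to the point set $P$.

Third, we must recognize the anchors and find $W$. The segments with an endpoint
in the closed window are examined one by one. Any other segment that meets the
window runs through it from side to side. If it is horizontal, it spans the full
width of a cell in the column of the anchor. So it is enough to know, for every
half-open cell, the lowest and the highest horizontal segment that spans it, and
to inspect $O(1)$ cells for each window.

To find the lowest ones, take the segments by increasing ordinate, and assign
each to those cells of its run that are still unassigned. Skipping the assigned
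cells is a union-find problem in which only consecutive intervals are united. By
Gabow and Tarjan~\cite{GT}, $O(n)$ such operations on $O(n)$ elements take
$O(n)$ time. The highest segments and the vertical ones are treated in the same
way. The segments are sorted only once, so each scale costs $O(n)$.
\end{proof}

\section{Conclusion}

Computing a conflict graph directly, as Seidel and Devillers did for connected
objects, confines the logarithmic cost of searching a Monge band to the steps of
its boundary. For the largest empty rectangle, a logarithmic number of grids
produce all the bands that matter, and their steps are few enough to be paid
for. With the lower bound of~\cite{MOS}, the complexity of the problem is
$\Theta(n\log n)$.

The reduction depends on the fact that the optimum covers a fraction
$\Omega(1/n)$ of the box. This can fail when the obstacles have positive area.
We do not know whether the method extends to the largest rectangle in a polygon
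with holes, for which an $O(n\log^2n)$ algorithm is given in~\cite{DMR}.

\end{document}
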